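\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{bigTheorem}{Theorem}
\renewcommand{\thebigTheorem}{\Alph{bigTheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbT}{\mathbb T}
\newcommand{\covD}{\mathbf D}
\newcommand{\bfH}{\mathbf H}
\newcommand{\bfu}{\mathbf u}
\newcommand{\calK}{\mathcal K}
\newcommand{\calN}{\mathcal N}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\rd}{\partial}
\newcommand{\ud}{\mathrm d}
\newcommand{\eps}{\epsilon}
\newcommand{\lmb}{\lambda}
\newcommand{\dlt}{\delta}
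\newcommand{\brk}[1]{\langle #1\rangle}
\newcommand{\nrm}[1]{\Vert #1\Vert}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pfstep}[1]{\medskip\noindent{\it #1.}}

\begin{document}

\title[Blow-up for massive Yang-Mills-Dirac]{Finite time blow-up for the massive Yang-Mills-Dirac equations on $\bbR^{1+3}$: An approach using sideways evolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that large data global regularity for the Yang-Mills equations on $\bbR^{1+3}$ does not survive the coupling to massive Dirac fields. For one fixed compact gauge group and representation, and for every value of the mass, we construct solutions with smooth, compactly supported data which blow up in finite time at a single point. The scale of concentration may be prescribed within a large class of functions, and the blow-up may be arbitrarily fast.

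The profile is an explicit static solution. Its collapse is driven by smooth incoming radiation, which we find by using the radius as the evolution variable. No information on the stability of the profile is needed.
\end{abstract}
\maketitle

\section{Introduction}

Smooth solutions to the Yang-Mills equations on $\bbR^{1+3}$ are global, whatever the size of the data. This is a theorem of Eardley and Moncrief \cite{EM}, who also allowed a Higgs field. Klainerman and Machedon \cite{KM} extended it to finite energy data. Oh \cite{Oh} gave another proof using the Yang-Mills heat flow, and suggested that his gauge would be useful for other non-abelian gauge field theories.

The matter fields of greatest physical interest are massive spinors. In this paper we prove that for them no general large data theorem of this kind can hold: the \emph{massive Yang-Mills-Dirac equations} form singularities from smooth, compactly supported data. The precise statement is in \S\ref{subsec:main}.

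\subsection{Background: The Yang-Mills-Dirac equations on $\bbR^{1+3}$}
We use the signature $(-+++)$. Let $\mathfrak G$ be a compact Lie group whose Lie algebra $\mathfrak g$ has a bi-invariant inner product $(\cdot,\cdot)$, and let $\mathcal V$ be a unitary representation of $\mathfrak G$. A $\mathfrak g$-valued 1-form $A$ has covariant derivative $\covD=\rd+A$ and curvature $F$. A Dirac field is a pair $\psi=(\psi^+,\psi^-)$ of functions with values in $\bbC^2\otimes\mathcal V$. For a mass $m\ge0$, the equations are
\begin{equation}\label{eq:YMD}\tag{YMD}
 i\covD_t\psi^\pm=\mp i\sigma_j\covD_j\psi^\pm+m\psi^\mp,\qquad \covD_\mu F^{\mu\nu}=-J^\nu .
\end{equation}
Here $\sigma_j$ are the Pauli matrices, and for $\xi\in\mathfrak g$,
\[
 (J^0,\xi)=\sum_\pm\brk{\psi^\pm,i\xi\psi^\pm},\qquad (J^j,\xi)=\sum_\pm\pm\brk{\psi^\pm,\sigma_j\,i\xi\psi^\pm}.
\]
The charge $\nrm{\psi(t)}_{L^2_x}^2$ is conserved. So is the energy, but its spinorial part has no sign, and it does not control $\nrm{F(t)}_{L^2_x}$. When $m=0$ the equations are invariant under $x^\mu\to\lmb x^\mu$, $A\to\lmb^{-1}A$, $\psi\to\lmb^{-3/2}\psi$, and the charge is critical for this scaling.

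\subsection{The large data problem and previous work}
For $m=0$, Choquet-Bruhat and Christodoulou \cite{CBC} proved global existence for small data. Local well-posedness at low regularity is due to Pecher \cite{Pecher}.

More is known in the abelian case, the Maxwell-Dirac system. Local existence goes back to Gross \cite{Gross}, and D'Ancona, Foschi and Selberg \cite{DFS} obtained it almost at the scaling regularity. Small data are treated globally in \cite{Georgiev,FST,HIS}, and in \cite{GO} for $m=0$ in higher dimensions. Solitary waves were found in \cite{EGS}. On $\bbR^{1+2}$, where the charge is subcritical, large solutions are global \cite{DS}. On $\bbR^{1+3}$, we know of no published result which decides, for any gauge group and any $m>0$, whether large smooth solutions stay smooth.

The pure Yang-Mills equations do blow up in four and more space dimensions \cite{CST,KST2,RR}. Our construction is closest in spirit to that of Krieger, Schlag and Tataru \cite{KST1,KST2}, in which a static solution is concentrated at a prescribed rate and the error is improved by successive elliptic corrections. That incoming radiation can dictate the rate is also the theme of \cite{JLR}.

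\subsection{Main idea of our approach}
We work in spherical symmetry, with the ansatz of Witten \cite{Witten}; see \cite{RY,FSY} for its coupling to spinors. In the radial gauge the equations take the form
\[
 r\rd_rX=\calN(X)+r(\mathcal B\rd_t+\mathcal M)X ,
\]
where $\calN$ is a polynomial and the constant matrix $\mathcal M$ contains the mass. We look for $X\sim\sum_k\lmb(t)^kX_k(t,y)$, where $y=r/\lmb(t)$ and $\lmb(t)\to0$ faster than any power as $t\to0^-$.

\subsubsection*{The profile}
The leading term $X_0$ is a static solution of the massless equations. We find one in closed form. Its spinors are zero modes which come from the sphere $\bbS^3$, like those of Loss and Yau \cite{LY} and Erd\H os and Solovej \cite{ES}.

\subsubsection*{The corrections}
Each $X_k$ solves a linear ODE in $y$. If $X_k$ grows more slowly than $y^k$, then $\lmb^kX_k$ is flat at $t=0$ for $r>0$. This is what makes the data smooth. The homogeneous solutions grow at most like $y^{5/2}$, so the orders $k\ge3$ cause no trouble. The order $k=1$ can be solved by hand, up to a linear Dirac equation.

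At the order $k=2$ there are up to three solvability conditions. We meet them by adding a few Dirac fields of amplitude $O(\lmb)$, whose currents act as controls. The heart of the paper is the proof that such controls always suffice. It uses a completeness property of squared eigenfunctions, an idea which goes back to Borg \cite{Borg}.

\subsubsection*{Sideways evolution}
Finally, we remove the error by solving the equation \emph{outwards in $r$}. Exchanging the roles of $t$ and $r$ is a classical device in one-dimensional control theory \cite{Li}. In this direction errors grow only polynomially, however unstable $X_0$ may be in time. The initial data are read off at the end.

\subsection{Statement of the Main Theorem}\label{subsec:main}

\begin{definition}
Let $\lmb:[-1,0)\to(0,1]$ be smooth, with $\lmb(t)\to0$ as $t\to0$. A smooth function $c(t)$ is \emph{moderate} if $|\rd_t^jc|\le C_{j,\dlt}\lmb^{-\dlt}$ for all $j\geq0$ and $\dlt>0$. We call $\lmb$ an \emph{admissible scale} if $\beta:=\lmb'/\lmb$ is moderate.
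\end{definition}

An example is $\lmb=e^{-1/|t|}$.

\begin{MainTheorem}[Finite time blow-up]
There exist an integer $1\le d\le4$, a bi-invariant inner product on the Lie algebra of $\mathfrak G=\mathrm{SU}(2)\times\bbT^d$, a unitary representation $\mathcal V$ of $\mathfrak G$, and constants $c_*,Q_*>0$ with the following property. For every $m\ge0$ and every admissible scale $\lmb$, there are $T>0$ and a smooth solution $(A,\psi)$ to \eqref{eq:YMD} on $[-T,0)\times\bbR^3$, in the temporal gauge $A_0=0$, such that:
\begin{enumerate}
\item The data $(A_j,F_{0j},\psi)$ at $t=-T$ belong to $C_c^\infty(\bbR^3)$.
\item The solution extends smoothly to $([-T,0]\times\bbR^3)\setminus\{(0,0)\}$.
\item As $t\to0^-$, we have
\[
 \lmb(t)\nrm{F(t)}_{L^2_x}^2\to c_*,\qquad |\psi(t)|^2\ud x\rightharpoonup|\psi(0)|^2\ud x+Q_*\dlt_0 .
\]
\end{enumerate}
No smooth solution with the same data exists beyond $t=0$, in any gauge.
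\end{MainTheorem}

\begin{remark}
Admissible scales can decay arbitrarily fast, so there is no universal upper bound on the blow-up rate. Indeed, let $\lmb_0>0$ be continuous on $[-1,0)$. Choose $b_n\ge1$ with $e^{-b_n}\le\lmb_0$ on $[-1,-2^{-n-2}]$, and define $\lmb=e^{-f}$ by
\[
 |t|=s(f):=\sum_{n\ge1}2^{-n}(1+f/b_n)^{-1}.
\]
If $|t|\le2^{-n-1}$ then $f\ge b_n$, so $\lmb\le\lmb_0$ near $t=0$. The derivatives of $s$ are bounded, and $|s'|\ge c(1+f)^{-2}$. Hence each derivative of $f$ is bounded by a power of $1+f$, and $\lmb$ is admissible.
\end{remark}

\begin{remark}
The representation $\mathcal V$ is a sum of at most $21$ singlets and doublets of $\mathrm{SU}(2)$. Nine of them are explicit. The others are selected from an explicit list by linear algebra, independently of $m$ and $\lmb$. The ratio of the coupling constants is tuned so that the static profile exists. We do not claim that the blow-up is stable, and the theorem does not decide the case of a single Dirac field coupled to a Maxwell field.
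\end{remark}

\subsection{Outline of the paper}
Notations are fixed in Section \ref{sec:not}. In Section \ref{sec:red} we reduce the Main Theorem to Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}. Section \ref{sec:pre} collects facts on linear ODEs and on $\bbS^3$. The profile is constructed in Section \ref{sec:A}, and the linearized static equations are analyzed in Section \ref{sec:lin}. Sections \ref{sec:B} and \ref{sec:C} contain the proofs of Theorems \ref{thm:B} and \ref{thm:C}. A list of symbols is given in the appendix.

\section{Notations and Conventions}\label{sec:not}
We write $r=|x|$ and $\omega=x/r$. The Pauli matrices are denoted by $\sigma_j$ when they act on spin, by $\tau_j$ when they act on $\mathrm{SU}(2)$ doublets, and by $\rho_j$ when they act on the two-dimensional fibres of \S\ref{subsec:sph}. We put $\sigma_\pm=(\sigma_1\pm i\sigma_2)/2$, and likewise for $\tau_\pm$. The vectors $\mathbf e_1,\dots,\mathbf e_d$ are the standard basis of $\bbR^d$.

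We write $f=O_*(y^p)$, near $0$ or near $\infty$, if $(y\rd_y)^if=O(y^p)$ there for every $i\ge0$. Constants $C$ may change from line to line.

Only the behavior of $\lmb$ near $t=0$ matters. We therefore modify it for $t\le-1/2$ and extend it to $(-\infty,0)$, so that it is constant for $t\le-2$. Moderate functions, which are then required to have bounded derivatives for $t\le-1$, form an algebra closed under differentiation.

\section{Reduction of the Main Theorem}\label{sec:red}

\subsection{Preliminaries}\label{subsec:sph}
An element of $\mathfrak g$ is a pair $(W,B)\in\bbR^3\times\bbR^d$. We give it the squared norm $|W|^2+\frac34|B|^2$.

\subsubsection*{Multiplets}
A \emph{multiplet} has a type, a charge $q\in\bbR^d$ and a sign $\eps=\pm1$. It is a Dirac field with values in $\bbC^2\otimes I\otimes\mathcal F$, where
\[
 (I,\mathcal F)=(\bbC,\bbC^2)\ \text{for type S},\quad(\bbC^2,\bbC)\ \text{for type D},\quad(\bbC^2,\bbC^3)\ \text{for type T}.
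\]
The gauge group acts trivially on the flavor space $\mathcal F$, and $\covD=\rd-\frac i2W\cdot\tau-iq\cdot B$, with $\tau=0$ for type S. If the charges generate a lattice in $\bbR^d$, then they are weights of a torus $\bbT^d$.

The current of a multiplet is multiplied by $\eps$. This is only a convenient notation. The map $(\psi^+,\psi^-)\mapsto(\sigma_2\overline{\psi^-},-\sigma_2\overline{\psi^+})$ takes solutions of the Dirac equation to solutions in the conjugate representation, with the same mass and the opposite current. So a multiplet with $\eps=-1$ stands for ordinary Dirac fields in the conjugate representation.

We shall always use the four \emph{base multiplets}
\begin{equation}\label{eq:base}
 (\mathrm D,\tfrac15\mathbf e_1,+),\qquad(\mathrm S,\tfrac45\mathbf e_1,-),\qquad(\mathrm T,\mathbf e_1,+),\qquad(\mathrm T,\mathbf e_1,-),
\end{equation}
numbered $1,\dots,4$. Further multiplets will be added in Section \ref{sec:lin}.

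\subsubsection*{Spherical symmetry}
Let rotations act simultaneously on $x$, on spin, on $I$, and irreducibly on $\mathcal F$ with generators $S_j$. Put $S_\pm=S_1\pm iS_2$. Invariant connections have the form
\[
 W\cdot\tau=(a\,\ud t+a_1\ud r)\,\omega\cdot\tau+(1-\Phi_1)(\omega\times\tau)\cdot\ud\omega+\Phi_2\,\tau\cdot\ud\omega,\qquad B=V\ud t+V_1\ud r,
\]
with coefficients depending on $(t,r)$. We set $\Phi=\Phi_1+i\Phi_2$.

An invariant multiplet is determined by the values $u=r\psi^+$ and $w=r\psi^-$ on the positive $x^3$-axis. These lie in the subspace of weight zero, which we call the fibre. Recall that $\sigma\cdot\nabla=\sigma\cdot\omega\,(\rd_r-r^{-1}\sigma\cdot L)$, where $L=-ix\times\nabla$. On invariant fields $L=-\frac12\sigma-\frac12\tau-S$. Hence $-i\sigma_j\covD_j$ acts on $u$ as
\begin{gather*}
 H=-i\Gamma\big(\rd_r-\tfrac i2a_1\tau-iq\cdot V_1\big)+r^{-1}\calK(\Phi),\\
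 \Gamma=\sigma_3,\qquad\tau=\tau_3,\qquad\calK=-i\sigma_+(\overline\Phi\tau_-+S_-)+i\sigma_-(\Phi\tau_++S_+).
\end{gather*}
In bases of weight vectors, these matrices are
\begin{align*}
 &\text{S:}&&\Gamma=\rho_3,\quad\tau=0,\quad\calK=\rho_2;\\
 &\text{D:}&&\Gamma=\rho_3,\quad\tau=-\rho_3,\quad\calK=\Phi_1\rho_2-\Phi_2\rho_1;\\
 &\text{T:}&&\begin{aligned}\Gamma&=\mathrm{diag}(1,-1,1,-1),\\ \tau&=\mathrm{diag}(1,1,-1,-1),\end{aligned}\qquad
 \calK=\begin{pmatrix}0&-i\sqrt2&0&0\\ i\sqrt2&0&i\Phi&0\\0&-i\overline\Phi&0&-i\sqrt2\\0&0&i\sqrt2&0\end{pmatrix}.
\end{align*}
In each case $\calK$ anticommutes with $\Gamma$. When $|\Phi|=1$, its eigenvalues are $\pm1$ for types S and D, and $\pm1,\pm2$ for type T.

The Dirac equation reads $i\covD_tu=Hu+mw$, $i\covD_tw=-Hw+mu$, where $\covD_t=\rd_t-iq\cdot V-\frac i2a\tau$. For multiplet 2 only, we replace $(u,w)$ by
\[
 e^{imtP_0/2}(u,\rho_1w),\qquad\text{where }P_0(u,w):=(w,u).
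\]
Since $\rho_1$ anticommutes with $H$ for type S, the new variables solve
\begin{equation}\label{eq:rot}
 i\covD_tu=Hu+m(\rho_1-\tfrac12)w,\qquad i\covD_tw=Hw+m(\rho_1-\tfrac12)u .
\end{equation}
Collect all $u$'s and $w$'s in one vector $\bfu$, and regard $\eps,q,\Gamma,\tau,\calK$ as block diagonal matrices. Where $-H$ occurs, we absorb the sign into $\Gamma$ and $\calK$. Then $i\covD_t\bfu=H\bfu+M\bfu$, with a constant Hermitian matrix $M$.

By symmetric criticality \cite{Palais}, \eqref{eq:YMD} for $r>0$ reduces to the Euler-Lagrange equations of
\begin{equation}\label{eq:Lag}
\begin{aligned}
 &\tfrac12r^2(\rd_ta_1-\rd_ra)^2+|\covD_t\Phi|^2-|\covD_r\Phi|^2-\frac{(1-|\Phi|^2)^2}{2r^2}\\
 &\qquad+\tfrac38r^2|\rd_tV_1-\rd_rV|^2+\re\brk{\eps\bfu,(i\covD_t-H-M)\bfu}.
\end{aligned}
\end{equation}
Here $\covD_t\Phi=\rd_t\Phi-ia\Phi$ and $\covD_r\Phi=\rd_r\Phi-ia_1\Phi$. A gauge function $\Lambda$ for the factor $\mathrm{SU}(2)$ acts by $\Phi\to e^{i\Lambda}\Phi$, $\bfu\to e^{i\Lambda\tau/2}\bfu$ and $(a,a_1)\to(a+\rd_t\Lambda,a_1+\rd_r\Lambda)$.

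\subsubsection*{The sideways system}
In the radial gauge $a_1=V_1=0$, put
\[
 X=(\Phi,P,\Pi,\hat a,e,\hat V,E,U):=(\Phi,\ r\rd_r\Phi,\ r\covD_t\Phi,\ ra,\ r^2\rd_ra,\ rV,\ r^2\rd_rV,\ r^{1/2}\bfu).
\]
The Euler-Lagrange equations for $\Phi,a,V,\bfu$ give
\begin{equation}\label{eq:SWfull}
\begin{aligned}
 r\rd_r\Phi&=P,\\
 r\rd_rP&=P-i\hat a\Pi-\Phi(1-|\Phi|^2)+\rd_{\overline\Phi}\brk{\eps U,\calK U}+r\rd_t\Pi,\\
 r\rd_r\Pi&=\Pi-i\hat aP-ie\Phi+r\rd_tP,\\
 r\rd_r\hat a&=\hat a+e,\qquad\ \ r\rd_re=-2\im(\overline\Phi\Pi)+\tfrac12\brk{\eps U,\tau U},\\
 r\rd_r\hat V&=\hat V+E,\qquad r\rd_rE=\tfrac43\brk{\eps U,qU},\\
 r\rd_rU&=\tfrac12U+i\Gamma\big(q\cdot\hat V+\tfrac12\hat a\tau-\calK\big)U-r\Gamma\rd_tU-ir\Gamma MU .
\end{aligned}
\end{equation}
We abbreviate this as
\begin{equation}\label{eq:SW}\tag{SW}
 r\rd_rX=\calN(X)+r(\mathcal B\rd_t+\mathcal M)X .
\end{equation}
Here $\calN$ is a polynomial, $\mathcal B$ and $\mathcal M$ are constant, and $\mathcal B$ is symmetric. The remaining Euler-Lagrange equations, those for $a_1$ and $V_1$, are
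\begin{equation}\label{eq:amp}
 \rd_te+2\im(\overline\Phi\rd_r\Phi)+\tfrac12\brk{\eps\bfu,\Gamma\tau\bfu}=0,\qquad\tfrac34\rd_tE+\brk{\eps\bfu,\Gamma q\bfu}=0 .
\end{equation}

A \emph{vacuum} is a constant $X$ with $|\Phi|=1$ and all other components zero. Let $X^0$ and $X^\infty$ be the vacua with $\Phi=1$ and $\Phi=-e^{-i\pi/4}$. At $X^0$, the matrix $\calN'$ has the following eigenvalues:
\begin{itemize}
\item $2,-1$ on $(\re\Phi,\re P)$ and on $(\im\Pi,e)$;
\item $1,0$ on $(\im\Phi,\im P)$ and on $(\hat V,E)$;
\item $1$ on $\re\Pi$ and on $\hat a$;
\item $\frac12\pm1$ on spinors of every type, and also $\frac12\pm2$ for type T.
\end{itemize}
By gauge invariance, the spectrum at every vacuum is contained in
\[
 \Sigma:=\{-\tfrac32,-1,-\tfrac12,0,1,\tfrac32,2,\tfrac52\}.
\]

For $c\in\bbR^d$, let $\iota c$ be the vector with $\hat V=c$ and all other components zero. We say that $X$ is \emph{regular at the axis} if there is a smooth function $c(t)$ such that $\rd_t^j(X-X^0-r\iota c(t))=O(r^{5/4})$ for all $j$, locally uniformly in $t$.

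\begin{lemma}\label{lem:axis}
A smooth solution to \eqref{eq:SW} on $I_0\times(0,r_0)$ which is regular at the axis defines a smooth solution to \eqref{eq:YMD} on $I_0\times\{|x|<r_0\}$.
\end{lemma}
\begin{proof}
By \eqref{eq:SWfull}, the quantity $r^{-1}\Pi-\covD_t\Phi$ is independent of $r$. It tends to zero with $r$, so it vanishes. By the Noether identities for the gauge invariance of \eqref{eq:Lag}, the left-hand sides in \eqref{eq:amp} are then independent of $r$, and they vanish for the same reason. So \eqref{eq:YMD} holds for $x\ne0$.

Near $x=0$ we have $A=O(1)$, $F=O(r^{-3/4})$ and $\psi=O(r^{-1/4})$, and the same holds for all time derivatives. The equations and the Bianchi identity express $\sigma\cdot\nabla\psi$, and the divergence and curl of the electric and magnetic fields, as polynomials in $A,F,\psi,\rd_tF,\rd_t\psi$. These relations hold across $x=0$ in the sense of distributions. With $p=7/2$, elliptic regularity gives $F,\psi\in W^{1,p}_{\rm loc}$, together with all time derivatives. In the radial gauge,
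\[
 A_j(x)=\int_0^1sx^kF_{kj}(sx)\,\ud s,\qquad A_0(x)=A_0(0)+\int_0^1x^kF_{k0}(sx)\,\ud s .
\]
As $p>3$, it follows that $A\in W^{k,p}_{\rm loc}$ whenever $F\in W^{k,p}_{\rm loc}$, and that this space is an algebra for $k\ge1$. Induction on $k$ gives smoothness.
\end{proof}

In the temporal gauge, the evolution equations of \eqref{eq:YMD} and the Bianchi identity form a semilinear symmetric hyperbolic system for $(A_j,F_{0j},F_{jk},\psi)$, with speed of propagation one. We use the standard theory of such systems \cite[Chapter 16]{Taylor}. Data in $C_c^\infty$ have a smooth solution for a time which depends only on their $H^2$ norm, and smooth solutions are unique in domains of dependence. The Gauss law and the relation between $F_{jk}$ and $A_j$ propagate along each line $x=\text{const}$.

\subsection{Reduction of the Main Theorem to Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}

\begin{bigTheorem}[The static profile]\label{thm:A}
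There is a solution $X_0$ to $y\rd_yX_0=\calN(X_0)$ on $(0,\infty)$ which satisfies \eqref{eq:amp}, has $P\not\equiv0$ and $U\not\equiv0$, and obeys
\[
 X_0=X^0+y\,\iota(\tfrac{15}4\mathbf e_1)+O_*(y^{3/2})\ \text{ near }0,\qquad X_0=X^\infty+O_*(y^{-1/2})\ \text{ near }\infty .
\]
Its only nonzero spinors are the components $u$ of the base multiplets.
\end{bigTheorem}

\begin{bigTheorem}[Approximate solutions]\label{thm:B}
One can choose $d\le4$ and at most six further multiplets, of types S and D, so that the following holds. The charges generate a lattice, and every vector of $\bbR^d$ is a nonnegative combination of the vectors $\eps_jq_j$. For every $m\ge0$ and every admissible $\lmb$, there is a smooth function $X^{\rm a}$ on $\bbR\times(0,1]$ such that:
\begin{enumerate}
\item $(r\rd_t)^jX^{\rm a}$ is bounded for every $j\ge0$, and $X^{\rm a}=X^\infty$ for $t\ge0$.
\item For $t<0$, $X^{\rm a}$ is regular at the axis, and $|X^{\rm a}-X_0(r/\lmb)|\le C\lmb^{1/8}r^{3/4}$.
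\item The error $\mathrm{Err}:=r\rd_rX^{\rm a}-\calN(X^{\rm a})-r(\mathcal B\rd_t+\mathcal M)X^{\rm a}$ satisfies $|\rd_t^j\mathrm{Err}|\le C_{j,N}r^N$ for all $j$ and $N$.
\end{enumerate}
\end{bigTheorem}

\begin{bigTheorem}[Sideways evolution]\label{thm:C}
For such $X^{\rm a}$, there are $r_0>0$ and a smooth solution $X$ to \eqref{eq:SW} on $[-1,1]\times(0,r_0]$ with $|\rd_t^j(X-X^{\rm a})|\le C_{j,N}r^N$ for all $j$ and $N$.
\end{bigTheorem}

\begin{proof}[Proof of the Main Theorem, assuming Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}]
By Lemma \ref{lem:axis}, $X$ gives a smooth solution to \eqref{eq:YMD} for $-1<t<0$ and $|x|<r_0$. It is smooth up to $t=0$ away from $x=0$. After shrinking $r_0$, we may assume that $|\Phi+e^{-i\pi/4}|\le\frac12$ for $r_0/2\le r\le r_0$ and small $|t|$.

\pfstep{Step 1. The data}
At $t=-T$, the Cauchy data are $(\Phi,\Pi,e,E,\bfu)$, with $a_1=V_1=0$. The constraints are the equations for $e$ and $E$ in \eqref{eq:SWfull}. We keep the data for $r\le r_0/2$. Between $r_0/2$ and $r_0$, we cut off $\log\Phi$, $\re(\Pi/\Phi)$, $e$ and $\bfu$ to zero. We then add to $\bfu$ bump functions supported in $r_0<r<2r_0$, so that $\int_0^\infty\brk{\eps\bfu,q\bfu}\ud r=0$. This is possible by the property of the vectors $\eps_jq_j$. Finally, we define $\im(\Pi/\Phi)$ and $E$ for $r\ge r_0/2$ by the two constraints.

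The resulting data lie in $C_c^\infty(\bbR^3)$. On $|x|\ge r_0/8$ they are bounded in every $C^k$, uniformly for small $T$.

\pfstep{Step 2. The solution}
Put the solution given by $X$ in the temporal gauge, by a gauge transform equal to the identity at $t=-T$. Next, multiply the data by a cutoff which vanishes for $|x|\le r_0/8$ and equals one for $|x|\ge r_0/4$, and solve the symmetric hyperbolic system. This second solution exists for a time independent of $T$, hence up to $t=0$ if $T$ is small. For $T<r_0/16$, the two solutions agree where
\[
 r_0/4+(t+T)\le|x|\le r_0/2-(t+T).
\]
Together they give a solution to \eqref{eq:YMD} satisfying (1) and (2).

\pfstep{Step 3. The asymptotics}
On $|x|\le r_0/4$, the integrals of $|F|^2=\sum_{\mu<\nu}|F_{\mu\nu}|^2$ and of $|\psi|^2$ are
\[
 8\pi\int\Big(|P|^2+|\Pi|^2+\tfrac12(1-|\Phi|^2)^2+\tfrac12e^2+\tfrac38|E|^2\Big)\frac{\ud r}{r^2},\qquad4\pi\int|U|^2\frac{\ud r}r .
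\]
For $X_0(r/\lmb)$ on the whole half-line, they equal $c_*/\lmb$ and $Q_*$, for some finite positive constants $c_*$ and $Q_*$. Now $X-X_0(r/\lmb)=O(r^{3/4})$ is bounded in $L^2(r^{-2}\ud r)$, which gives the first limit in (3). The same difference converges in $L^2(r^{-1}\ud r)$ to $X(0,r)-X^\infty$ as $t\to0$, while the spinor of $X_0(r/\lmb)$ concentrates at $r=0$. This gives the second limit.

Any smooth solution can be put in the temporal gauge, where it is unique. The last assertion of the theorem follows.
\end{proof}

\section{Preliminaries}\label{sec:pre}

\subsection{Linear ODEs with two ends}
Consider a real linear system
\begin{equation}\label{eq:ode}
 y\rd_yY-\mathcal A(y)Y=\mathcal G,\qquad0<y<\infty .
\end{equation}
Assume that $\mathcal A=\mathcal A_0+O_*(y)$ near $0$ and $\mathcal A=\mathcal A_\infty+O_*(y^{-1/2})$ near $\infty$, and that the spectra of $\mathcal A_0$ and $\mathcal A_\infty$ lie in $\Sigma$. For $p\notin\Sigma$, the system for $y^{-p}Y$ has an exponential dichotomy at each end in the variable $\log y$. This has two standard consequences \cite{Coppel}.
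\begin{enumerate}
\item[(i)] If $\mathcal G=O_*(y^p)$ at one end, then some solution is $O_*(y^p)$ at that end.
\item[(ii)] The homogeneous solutions which are $O(y^p)$ at $\infty$ form a space $\calS_\infty(p)$ whose dimension is the number of eigenvalues of $\mathcal A_\infty$ below $p$. The same holds at $0$, with the eigenvalues of $\mathcal A_0$ above $p$. These solutions are $O_*(y^p)$.
\end{enumerate}

\begin{lemma}\label{lem:fred}
Suppose that $\varpi_0$ is a constant symplectic form such that $\varpi=y^{-1}\varpi_0$ is independent of $y$ on pairs of homogeneous solutions. Let $\calS$ be a Lagrangian space of homogeneous solutions, all bounded near $0$. Let $p\in\{\frac34,\frac74\}$, and let $\mathcal G$ be $O_*(y^{5/4})$ near $0$ and $O_*(y^p)$ near $\infty$. If
\[
 \int_0^\infty\varpi_0(\mathcal G,z)\frac{\ud y}{y^2}=0\qquad\text{for all }z\in\calS\cap\calS_\infty(1-p),
\]
then \eqref{eq:ode} has a solution which lies in $\calS+O_*(y^{5/4})$ near $0$ and is $O_*(y^p)$ near $\infty$.
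\end{lemma}
\begin{proof}
As $1-p\notin\Sigma$, the elements of $\calS_\infty(1-p)$ are $O(y^{1-p-\dlt})$ for some $\dlt>0$. Letting $y\to\infty$, we see that they are $\varpi$-orthogonal to $\calS_\infty(p)$. Conservation of $\varpi$ makes the spectrum of $\mathcal A_\infty$ symmetric about $\frac12$. By (ii), the space $\calS_\infty(1-p)$ is therefore the whole annihilator of $\calS_\infty(p)$.

Let $Y^0$ and $Y^\infty$ be the solutions given by (i) at the two ends, with exponents $\frac54$ and $p$. For $z\in\calS\cap\calS_\infty(1-p)$, the quantity $\varpi(Y^0,z)$ tends to zero at $0$, and $\varpi(Y^\infty,z)$ tends to zero at $\infty$. Both have derivative $y^{-2}\varpi_0(\mathcal G,z)$. So $\varpi(Y^0-Y^\infty,z)$ equals the integral in the statement, which is zero. Hence $Y^0-Y^\infty\in\calS+\calS_\infty(p)$, and the lemma follows.
\end{proof}

\subsection{Time reversal}
On each fibre, define the antilinear involution
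\[
 \calR(u^1,\dots,u^n)=-(\overline{u^n},\dots,\overline{u^1}).
\]
It commutes with $\calK$ and $M$, and anticommutes with $\Gamma$ and $\tau$. We call $u$ \emph{real} if $\calR u=u$; then $\brk{u,\Gamma u}=\brk{u,\tau u}=0$.

Extend $\calR$ to $X$ by changing the signs of $\Pi,\hat a,e$ and fixing $\Phi,P,\hat V,E$. By \eqref{eq:SWfull}, $\calR$ commutes with $\calN$ and $\mathcal M$, and anticommutes with $\mathcal B$.

\subsection{The static problem on $\bbS^3$}\label{subsec:S3}
For static fields we write $y$ in place of $r$. Let
\[
 y=\tan(\chi/2),\qquad\Omega=1+\cos\chi,\qquad\text{so that}\quad\ud\chi=\Omega\,\ud y,\quad\sin\chi=\Omega y .
\]
Then $\chi$ is the polar angle on the conformal compactification $\bbS^3$ of $\bbR^3$. A prime denotes $\rd_\chi$. Consider static fields with $M=0$, $a=V_1=0$ and real $u_j$, all $w_j$ being zero. Write $V=\Omega v\,\mathbf e_1$ and $a_1=\Omega\alpha$, and let $q_j$ stand for $q_j\cdot\mathbf e_1$. By \eqref{eq:Lag}, such fields are solutions exactly when they are critical points of
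\begin{equation}\label{eq:func}
 \mathcal E_b+\sum_j\eps_j\int_0^\pi\brk{u_j,(\bfH-q_jv)u_j}\,\ud\chi,\qquad\bfH=-i\Gamma(\rd_\chi-\tfrac i2\alpha\tau)+\frac{\calK(\Phi)}{\sin\chi},
\end{equation}
where
\[
 \mathcal E_b=\int_0^\pi\Omega\Big(|\Phi'-i\alpha\Phi|^2+\frac{(1-|\Phi|^2)^2}{2\sin^2\chi}\Big)-\frac38\big(\Omega v'^2+(1+2\cos\chi)v^2\big)\sin^2\chi\ \ud\chi .
\]
Here we used $\int y^2|\rd_yV|^2\ud y=\int\Omega^{-1}((\Omega v)')^2\sin^2\chi\,\ud\chi$ and integrated by parts. The equations for $a$ and $V_1$ hold because the spinors are real.

We denote a perturbation of the gauge field by $h=(\dlt v,\dlt\alpha,\phi_1,\phi_2)$, where $\dlt\Phi=\phi_1+i\phi_2$. Let $\dlt\bfH(h)$ be the resulting change in $\bfH-qv$, and put
\[
 J[u,\tilde u](h)=\re\int_0^\pi\brk{u,\dlt\bfH(h)\tilde u}\,\ud\chi .
\]

\subsubsection*{Homogeneous connections}
For $0<\gamma\le1$, consider
\begin{equation}\label{eq:hom}
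 \Phi=\cos\chi+i\gamma\sin\chi,\qquad\alpha=\gamma,\qquad b:=1-\gamma^2 .
\end{equation}
Then $\Phi'-i\alpha\Phi=-b\sin\chi$ and $1-|\Phi|^2=b\sin^2\chi$.

Identify $\bbS^3$ with $\mathrm{SU}(2)$ through $g=\cos\chi+i\sin\chi\,\omega\cdot\tau$. The gauge function $\Lambda=-\chi$ turns \eqref{eq:hom} into $W\cdot\tau=i(1-\gamma)g^{-1}\ud g$, which is left invariant. We use this gauge and the left invariant orthonormal frame to regard our fields as vector-valued functions on $\bbS^3$. We say that such a field has \emph{degree} $n$ if its components are spherical harmonics of degree $n$. Left invariant operators preserve the degree.

For a doublet, $u$ corresponds to a spinor $\Psi$ on $\bbS^3$ with $|\Psi|=|u|/\sin\chi$. The operator $\bfH$ corresponds to the Dirac operator
\begin{equation}\label{eq:DS3}
 \tfrac32+2\sigma\cdot\mathbf L+\tfrac{1-\gamma}2\,\sigma\cdot\tau ,
\end{equation}
where the left invariant angular momentum $\mathbf L$ has spin $n/2$ in degree $n$. Type S is gauge equivalent to type D with $\gamma=1$.

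Put $\ell=n(n+2)$, $s_n=\sin(n+1)\chi$ and $\hat s_n=s_n'-\cot\chi\,s_n$. Then
\begin{equation}\label{eq:sn}
 \hat s_n'+\cot\chi\,\hat s_n=-\ell s_n,\qquad\int_0^\pi\hat s_n^2=\ell\int_0^\pi s_n^2 .
\end{equation}
The functions $s_n/\sin\chi$ and $\omega\hat s_n/\sin\chi$ are harmonics of degree $n$.

Write a real spinor of type D as $u=f_1(1,-1)/\sqrt2+f_2(i,i)/\sqrt2$. For a general connection,
\begin{equation}\label{eq:HD}
 \bfH\begin{pmatrix}f_1\\f_2\end{pmatrix}=\begin{pmatrix}f_2'\\-f_1'\end{pmatrix}+\frac\alpha2\begin{pmatrix}f_1\\f_2\end{pmatrix}+\frac1{\sin\chi}\begin{pmatrix}\Phi_2&\Phi_1\\\Phi_1&-\Phi_2\end{pmatrix}\begin{pmatrix}f_1\\f_2\end{pmatrix}.
\end{equation}
For the connection \eqref{eq:hom}, this gives
\begin{equation}\label{eq:block}
 \bfH(s_n,0)=(\tfrac{3\gamma}2s_n,-\hat s_n),\qquad\bfH(0,\hat s_n)=(-\ell s_n,-\tfrac\gamma2\hat s_n).
\end{equation}

\begin{lemma}\label{lem:spec}
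For $n\ge0$, let $\kappa=\gamma\pm\sqrt{\ell+\gamma^2}$, with only the sign $+$ if $n=0$.
\begin{enumerate}
\item The spinor $(\kappa s_n,-\hat s_n)$ is an eigenfunction of type D and degree $n$, with eigenvalue $\kappa-\gamma/2$.
\item For $\gamma=\frac14$, the numbers $-\frac38$ and $-\frac{15}8$ are not eigenvalues of \eqref{eq:DS3}, and $\frac{15}8$ is an eigenvalue only in degrees $0$ and $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{eq:block}. For (2), decompose the spinors of degree $n$ under $\mathbf L+\frac12\sigma+\frac12\tau$. The part of spin $n/2$ contains the invariant spinors of type D, so by Schur's lemma its eigenvalues are those in (1). On the parts of spin $n/2+1$ and $n/2-1$ we have $\sigma\cdot\tau=1$, and $2\sigma\cdot\mathbf L$ equals $n$ and $-n-2$, respectively. The full list of eigenvalues is therefore
\[
 \tfrac18\pm\sqrt{\ell+\tfrac1{16}},\qquad n+\tfrac{15}8,\qquad-n-\tfrac18\quad(n\ge2),
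\]
and (2) follows by inspection.
\end{proof}

\subsubsection*{Perturbations of degree $n$}
In the left invariant frame, $h$ consists of the scalar $\dlt v$ and a $3\times3$ matrix. The symmetric part of the matrix is $\dlt\alpha\,\omega\otimes\omega+(\phi_2/\sin\chi)(1-\omega\otimes\omega)$, and its antisymmetric part is dual to $\pm\omega\phi_1/\sin\chi$. The scalar, the trace, the antisymmetric part and the symmetric trace-free part have angular momenta $0,0,1,2$. So the space $Z_n$ of perturbations of degree $n$ has dimension $2$ for $n=0$, dimension $3$ for $n=1$, and dimension $4$ for $n\ge2$. It contains
\begin{equation}\label{eq:hp}
 h_n(p_0,p_1,p_2):=\Big(p_0\frac{s_n}{\sin\chi},\ p_1\frac{s_n}{\sin\chi},\ p_2\hat s_n,\ p_1s_n\Big).
\end{equation}
These exhaust $Z_0$ and $Z_1$.

The \emph{gauge modes} are $h=(0,\Lambda',-\gamma\Lambda\sin\chi,\Lambda\cos\chi)$. For $n\ge1$, the gauge mode with $\Lambda=\hat s_n/\sin\chi$ lies in $Z_n$. For $n\ge2$, its symmetric trace-free part, which is a multiple of $\Lambda'-\Lambda\cot\chi$, is nonzero. Hence this mode and \eqref{eq:hp} span $Z_n$.

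If $u$ and $\tilde u$ are eigenfunctions with the same eigenvalue, then $J[u,\tilde u]$ vanishes on gauge modes, by gauge covariance.

\section{The static profile: Proof of Theorem \ref{thm:A}}\label{sec:A}
From now on we take the connection \eqref{eq:hom} and the constant $v=v_0$, with
\[
 \gamma=\tfrac14,\qquad b=\tfrac{15}{16},\qquad v_0=\tfrac{15}8 .
\]

\pfstep{Step 1. Zero modes}
By \eqref{eq:block}, the spinor $\xi_D$ with $(f_1,f_2)=(\sin\chi,0)$ has the eigenvalue $\frac38=\frac15v_0$. The corresponding spinor of type S,
\[
 \xi_S=\tfrac1{\sqrt2}\sin\chi\,(e^{i\chi/2},-e^{-i\chi/2}),
\]
has the eigenvalue $\frac32=\frac45v_0$.

A real spinor of type T has the form $\sin\chi\,(\sqrt2\,\Xi,-\overline N,N,-\sqrt2\,\overline\Xi)$. The equation $\bfH u=v_0u$ becomes
\begin{align*}
 v_0\Xi&=-i\Xi'-i\cot\chi\,\Xi-\tfrac\gamma2\Xi+i\overline N/\sin\chi,\\
 v_0N&=-iN'-i\cot\chi\,(N-\overline N)+\tfrac\gamma2N+\gamma\overline N+2i\overline\Xi/\sin\chi .
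\end{align*}
Substitution shows that it has the two solutions
\[
 \xi_0:\ (\Xi,N)=(-ie^{i\chi},\,i),\qquad\qquad\xi_1:\ (\Xi,N)=(i,\ 2\sin\chi-i\cos\chi).
\]
By (ii), they span the solutions which are regular at $\chi=0$. Their pointwise products are
\begin{equation}\label{eq:dens}
 |\xi_0|^2=6\sin^2\chi,\quad\brk{\xi_0,\xi_1}=-6\cos\chi\sin^2\chi,\quad|\xi_1|^2=6(2-\cos^2\chi)\sin^2\chi .
\end{equation}
The spinor $\xi_0$ is constant in the left invariant frame, and $\xi_1$ is orthogonal to it. By Lemma \ref{lem:spec}, $\xi_1$ has degree $1$.

\pfstep{Step 2. Currents}
From \eqref{eq:HD} and the matrices for type T we find, with the charges \eqref{eq:base},
\begin{align*}
 J[\xi_D,\xi_D]&=\int_0^\pi(\tfrac12\dlt\alpha-\tfrac15\dlt v)\sin^2\chi+\phi_2\sin\chi\ \ud\chi,\\
 J[\xi_S,\xi_S]&=-\tfrac45\int_0^\pi\dlt v\sin^2\chi\ \ud\chi,\\
 J[\xi_0,\xi_1]&=\int_0^\pi(\dlt\alpha+6\dlt v)\cos\chi\sin^2\chi+2\phi_2\cos\chi\sin\chi+4\phi_1\sin^2\chi\ \ud\chi .
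\end{align*}
The first variation of $\mathcal E_b$ is
\[
 -2b\int_0^\pi\Omega\big((\phi_1\sin\chi)'+2\gamma\phi_2\sin\chi+\gamma\dlt\alpha\sin^2\chi\big)\ud\chi-\tfrac34v_0\int_0^\pi(1+2\cos\chi)\dlt v\sin^2\chi\,\ud\chi .
\]
After an integration by parts in the first term, this equals
\[
 -\tfrac{15}{16}J[\xi_D,\xi_D]+\tfrac{255}{128}J[\xi_S,\xi_S]-\tfrac{15}{32}J[\xi_0,\xi_1].
\]
Therefore we obtain a critical point of \eqref{eq:func} by setting
\begin{equation}\label{eq:sol}
 u_1=\sqrt{\tfrac{15}{16}}\,\xi_D,\quad u_2=\sqrt{\tfrac{255}{128}}\,\xi_S,\quad u_3=\sqrt{\tfrac{15}{128}}\,(\xi_0+\xi_1),\quad u_4=\sqrt{\tfrac{15}{128}}\,(\xi_0-\xi_1).
\end{equation}

\pfstep{Step 3. Radial gauge}
Apply the gauge function $\Lambda=-\gamma\chi$. Then $a_1=0$, and $\Phi=e^{-i\gamma\chi}(\cos\chi+i\gamma\sin\chi)$ is $1+O_*(y^2)$ near $0$ and $-e^{-i\pi/4}+O_*(y^{-2})$ near $\infty$. Moreover $V=\frac{15}4(1+y^2)^{-1}\mathbf e_1$, and each $u_j$ is $O_*(y)$ near $0$ and $O_*(y^{-1})$ near $\infty$. This proves Theorem \ref{thm:A}. Note that $\calR X_0=X_0$. \qed

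\section{Analysis of the linearized static equations}\label{sec:lin}
Let $\mathcal L=y\rd_y-\calN'(X_0)$. We call the gauge field and the components $u_1,\dots,u_4$ \emph{active}, and all other spinor components \emph{passive}. The polynomial $\calN$ commutes with changing the sign of the passive components, and these vanish in $X_0$. So $\mathcal L$ preserves the splitting into active and passive parts. It also commutes with $\calR$.

\subsection{The passive components}
On each passive component, $\mathcal L$ is a static Dirac operator. Lemma \ref{lem:fred} applies, with $\varpi_0=2\re\brk{\eps U,i\Gamma\tilde U}$ and with $\calS$ the space of solutions which are $O(y^{5/4})$ near $0$. An element of $\calS\cap\calS_\infty(\frac14)$ is $O(y^{-1/4})$ at $\infty$. It therefore lies in $H^1(\bbS^3)$, and is an eigenfunction of $\bfH$.

\begin{lemma}\label{lem:passive}
\begin{enumerate}
\item There is a passive $Y^{\rm m}$ with $\mathcal LY^{\rm m}=y\mathcal MX_0$ and $\calR Y^{\rm m}=Y^{\rm m}$, which is $O_*(y^{5/4})$ near $0$ and $O_*(y^{3/4})$ near $\infty$. Its only nonzero components are $w_1,\dots,w_4$.
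\item Assume that the further multiplets are of types S and D. If $\mathcal G$ is passive, $O_*(y^{5/4})$ near $0$ and $O_*(y^{7/4})$ near $\infty$, then $\mathcal LY=\mathcal G$ has a solution with the same bounds.
\end{enumerate}
\end{lemma}
\begin{proof}
For $w_1,w_3,w_4$, an obstruction would be an eigenfunction with eigenvalue $-q_jv_0\in\{-\frac38,-\frac{15}8\}$. By Lemma \ref{lem:spec} there is none. For $w_2$, by \eqref{eq:rot}, the only condition in (1) is
\[
 \int_0^\infty\brk{\xi_S,(\rho_1-\tfrac12)\xi_S}\,\ud y=\int_0^\pi(-\cos\chi-\tfrac12)(1-\cos\chi)\,\ud\chi=0 ,
\]
which holds. Taking the $\calR$-invariant part of the solution proves (1).

For (2), it remains to consider components of types S and D. Their exponents at $\infty$ are $-\frac12$ and $\frac32$, so $\calS_\infty(-\frac34)=0$.
\end{proof}

\subsection{The active components}
We restrict $\mathcal L$ to active, $\calR$-invariant vectors $(\Phi,P,\hat V,E,U)$. There it is the linearization of a variational equation, and Green's formula provides
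\[
 \varpi_0(Y,\tilde Y)=2\re(\overline\Phi\tilde P-\overline P\tilde\Phi)+\tfrac34(E\cdot\tilde{\hat V}-\hat V\cdot\tilde E)+2\re\brk{\eps U,i\Gamma\tilde U}.
\]
Let $\calS$ be spanned by the following homogeneous solutions:
\begin{itemize}
\item those which are $O(y^{5/4})$ near $0$;
\item those of the form $y\iota c+O(y^{5/4})$ with $c\in\bbR^d$, which exist by (i);
\item the constant gauge rotation $Y^{\rm g}=(i\Phi,iP,0,0,\frac i2\tau U)$ of $X_0$.
\end{itemize}
Letting $y\to0$ shows that $\varpi$ vanishes on $\calS$. By (ii) and the list of eigenvalues, $\calS$ has half the full dimension, so it is Lagrangian. The space of obstructions is
\[
 \mathcal Z:=\calS\cap\calS_\infty(-\tfrac34).
\]
It has dimension at most $3$. Indeed, the exponents below $-\frac34$ are $-1$, once, and $-\frac32$, once for each multiplet of type T. For $z\in\mathcal Z$, the components of $\dlt V$ orthogonal to $\mathbf e_1$ are regular, harmonic and decaying, hence zero. So $\mathcal Z$ does not depend on $d$ or on the further multiplets.

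Let $\mathcal C$ be the set of eigenfunctions in Lemma \ref{lem:spec}(1): those of type D, with $\gamma=\frac14$, and those of type S, with $\gamma=1$. To $u\in\mathcal C$ we assign the charge $q_u$ for which $q_uv_0$ is its eigenvalue. The functional $J[u,u]$ is formed with this charge.

\begin{proposition}[Completeness of the controls]\label{prop:key}
If $z\in\mathcal Z$ and $J[u,u]$ vanishes on $z$ for every $u\in\mathcal C$, then $z=0$.
\end{proposition}

\begin{proof}
\pfstep{Step 1. Passage to $\bbS^3$}
The identity $\varpi(Y^{\rm g},z)=0$ is the linearization of the first equation in \eqref{eq:amp}. So $z$ solves all the linearized equations of \eqref{eq:func}, including the one for $\alpha$.

We return to the gauge \eqref{eq:hom}. We remove the multiple of $Y^{\rm g}$ at $\chi=0$ by subtracting a gauge mode whose $\Lambda$ is constant near $0$ and vanishes near $\pi$. Call the result $(h,\dlt u_j)$. As fields on $\bbS^3$, these are $O(\varrho^{-1/4})$ with gradient $O(\varrho^{-5/4})$, where $\varrho$ is the distance to the poles. Hence they belong to $H^1(\bbS^3)$. In addition, $\dlt u_j=O(y^{-5/4})$ at $\infty$, so that
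\begin{equation}\label{eq:south}
 \dlt u_j/\sin\chi\to0\qquad\text{as }\chi\to\pi .
\end{equation}
Points have zero capacity, so the linearized equations hold weakly on all of $\bbS^3$. If $Q$ is the quadratic part of $\mathcal E_b$, they are
\begin{gather}
 (\bfH-q_jv_0)\dlt u_j=-\dlt\bfH(h)u_j,\label{eq:lin1}\\
 Q(h,\tilde h)+\sum_{j=1}^4\eps_jJ[\dlt u_j,u_j](\tilde h)=0\qquad\text{for all }\tilde h .\label{eq:lin2}
\end{gather}
We write $h=\sum_nh^{(n)}$ with $h^{(n)}\in Z_n$.

\pfstep{Step 2. Even degrees}
We claim that $h^{(0)}=0$, and that $h^{(2k)}$ is a gauge mode for every $k\ge1$. The first claim follows from the formulas for $J[\xi_S,\xi_S]$ and $J[\xi_D,\xi_D]$.

For the second, we argue by induction on $k$. If $u\in\mathcal C$ has degree $k$, then $J[u,u]$ involves only the even degrees up to $2k$, and it vanishes on gauge modes. So $J[u,u]$ vanishes on $h^{(2k)}$, which up to a gauge mode equals $h_{2k}(p_0,p_1,p_2)$.

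Let $\Theta=s_{2k}/\sin\chi$ and $I_k=\int_0^\pi\Theta s_k^2\,\ud\chi$. The function $\Theta$ is a polynomial of degree $2k$ in $\cos\chi$, orthogonal to all polynomials of lower degree for the weight $\sin^2\chi$. The functions $s_k^2$, $\hat s_k^2$ and $(s_k\hat s_k)'$, divided by $\sin^2\chi$, are polynomials of degree $2k$ in $\cos\chi$. Their leading coefficients are in the ratio $1:-k^2:-2k(k+1)$. Hence $I_k\neq0$, and
\[
 \int_0^\pi\Theta\hat s_k^2=-k^2I_k,\qquad\int_0^\pi\frac{\hat s_{2k}}{\sin\chi}s_k\hat s_k=\int_0^\pi\Theta's_k\hat s_k=2k(k+1)I_k .
\]
For $u=(\kappa s_k,-\hat s_k)$ of type D, formula \eqref{eq:HD} now gives
\[
 I_k^{-1}J[u,u]=-q_up_0(\kappa^2-k^2)+\tfrac12p_1(3\kappa^2+k^2)-4k(k+1)p_2\kappa .
\]
For type S only the first term is present. Taking $\kappa=k+2$ there, we get $p_0=0$. The two values $\kappa_\pm$ for type D then give a linear system for $(p_1,p_2)$. Its determinant is a nonzero multiple of $(\kappa_+-\kappa_-)(3\kappa_+\kappa_--k^2)$. Since $\kappa_+\kappa_-=-k(k+2)$, it does not vanish, and $p_1=p_2=0$.

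\pfstep{Step 3. Odd degrees $n\ge3$}
Smooth gauge modes, with their spinor parts, solve \eqref{eq:lin1} and \eqref{eq:lin2}. After subtracting three of them, we may assume that $h^{(n\pm1)}=0$ and $h^{(n)}=h_n(p_0,p_1,p_2)$. We take $\tilde h\in Z_n$ in \eqref{eq:lin2} and examine the terms.

By \eqref{eq:lin1}, $\dlt u_j$ equals $-G_j\,\dlt\bfH(h)u_j$ plus a zero mode. Here $G_j$ is the partial inverse of $\bfH-q_jv_0$, which preserves degrees. The zero modes give currents of degree at most $2$, which vanish on $\tilde h$.

By \eqref{eq:sol} and $\eps_3=-\eps_4$, the remaining terms for $j=3,4$ add up to an expression which is linear in $\xi_0$ and linear in $\xi_1$. As these have degrees $0$ and $1$, it involves only $h^{(n\pm1)}$. The terms of $Q$ with the factor $\cos\chi$ also involve only $h^{(n\pm1)}$. All these contributions vanish.

What is left involves only $h^{(n)}$. It is the polarization of the quadratic form
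\[
 Q_n=Q^{(0)}-\tfrac{15}{16}\brk{G_1\dlt\bfH\xi_D,\dlt\bfH\xi_D}_{L^2}+\tfrac{255}{128}\brk{G_2\dlt\bfH\xi_S,\dlt\bfH\xi_S}_{L^2},
\]
where $Q^{(0)}$ is $Q$ with $\Omega$ and $1+2\cos\chi$ replaced by $1$. We evaluate $Q_n$ on \eqref{eq:hp}, in units of $\int_0^\pi s_n^2$, and write $s=s_n$, $\hat s=\hat s_n$.

The magnetic part of $Q^{(0)}$ is the integral of
\[
 (p_2\hat s'+2\gamma p_1s)^2+(p_1-\gamma p_2)^2\hat s^2+2(p_2\hat s\cot\chi+\gamma p_1s)^2-3bp_1^2s^2-bp_2^2\hat s^2 .
\]
We use \eqref{eq:sn}, together with its consequence $\int(2\ell s\hat s\cot\chi+3\hat s^2\cot^2\chi)=-\int\hat s^2$. This gives
\[
 Q^{(0)}=\ell(\ell-2b)p_2^2-6\gamma\ell p_1p_2+(\ell+9\gamma^2-3)p_1^2-\tfrac38(\ell+1)p_0^2 .
\]
Next, $\dlt\bfH\xi_D=(\eta s,p_2\hat s)$ with $\eta=\frac32p_1-\frac15p_0$. Inverting \eqref{eq:block}, we find
\[
 \brk{G_1\dlt\bfH\xi_D,\dlt\bfH\xi_D}_{L^2}=\frac{2\gamma}\ell\eta^2-2\eta p_2 .
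\]
The same computation with $\gamma=1$ gives $\brk{G_2\dlt\bfH\xi_S,\dlt\bfH\xi_S}_{L^2}=\frac2\ell(\frac45p_0)^2$. Therefore
\begin{align*}
 Q_n(0,p_1,p_2)&=\ell\Big(\ell-\frac{15}8\Big)p_2^2-\Big(\frac{3\ell}2-\frac{45}{16}\Big)p_1p_2+\Big(\ell-\frac{39}{16}-\frac{135}{128\ell}\Big)p_1^2,\\
 Q_n(p_0,0,0)&=-\Big(\frac38(\ell+1)+\frac3{160\ell}-\frac{51}{20\ell}\Big)p_0^2 .
\end{align*}
Since $\ell\ge15$, the first form is at least $\frac78\ell^2p_2^2-\frac32\ell|p_1p_2|+\frac45\ell p_1^2$, which is positive definite. The second is negative definite. Choosing $\tilde h=h_n(-p_0,p_1,p_2)$, we get
\[
 Q_n(0,p_1,p_2)-Q_n(p_0,0,0)=0 .
\]
So $p_0=p_1=p_2=0$, and the original $h^{(n)}$ is a gauge mode.

\pfstep{Step 4. Degree one}
Pair \eqref{eq:lin1} for $j=3,4$ with $\xi_0$, and subtract. This gives $J[\xi_0,\xi_1](h)=0$. The functional $J[\xi_0,\xi_1]$ has degree one and is nonzero. So its kernel in $Z_1$ has dimension two, and it contains $h^{(1)}$.

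Differentiating the rescalings of the profile gives a smooth solution of \eqref{eq:lin1} and \eqref{eq:lin2}, namely
\[
 h^{\rm s}=(v_0\cos\chi,\ \gamma\cos\chi,\ -\sin^2\chi,\ \gamma\sin\chi\cos\chi)\in Z_1,\qquad\dlt u_j^{\rm s}=(\sin\chi\,\rd_\chi+\tfrac12)u_j .
\]
Thus $h^{\rm s}$ and the gauge mode span that kernel. It follows that, for some $c\in\bbR$, every component of $h-ch^{\rm s}$ is a gauge mode. By ellipticity, $h-ch^{\rm s}$ is the gauge mode of a function $\Lambda\,\omega\cdot\tau$ in $H^2(\bbS^3)$. This function is continuous, so $\Lambda(\pi)=0$.

Subtract this gauge mode and $c$ times the scaling solution. What remains has $h=0$. Its spinors $k_j$ are therefore zero modes, and \eqref{eq:lin2} with $\tilde h=(\dlt v,0,0,0)$ gives
\begin{equation}\label{eq:last}
 \sum_j\eps_jq_j\brk{k_j,u_j}=0\qquad\text{pointwise}.
\end{equation}
At $\chi=\pi$, the scaling solution equals $-\frac12u_j$ to leading order. By \eqref{eq:south}, the zero mode $k_j-\frac c2u_j$ vanishes at this pole of $\bbS^3$. Divide \eqref{eq:last} by $\sin^2\chi$ and let $\chi\to\pi$. We get $c=0$, because
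\[
 \sum_j\eps_jq_j|u_j|^2=-\tfrac34v_0(1+2\cos\chi)\sin^2\chi .
\]
So each $k_j$ vanishes at the pole. Hence $k_1=k_2=0$, and $k_3,k_4$ are real multiples of $\xi_1-\xi_0$. By \eqref{eq:dens}, the functions $\brk{\xi_1-\xi_0,\xi_0}$ and $\brk{\xi_1-\xi_0,\xi_1}$ are linearly independent. Now \eqref{eq:last} gives $k_3=k_4=0$.

We have shown that $z$ is a gauge mode. It is in the radial gauge, so its $\Lambda$ is constant. As $z$ decays at infinity, it vanishes.
\end{proof}

\subsection{Choice of the further multiplets}\label{subsec:choice}
Let $d-1=\dim\mathcal Z\le3$. By Proposition \ref{prop:key}, there are $u^{(2)},\dots,u^{(d)}\in\mathcal C$ whose functionals $J[u^{(\nu)},u^{(\nu)}]$ form a basis of the dual of $\mathcal Z$. For each $\nu$, we add two multiplets of the type of $u^{(\nu)}$, with the signs $+$ and $-$, and with the charge
\[
 q_{u^{(\nu)}}\mathbf e_1+\mathbf e_\nu .
\]
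These charges and $\frac15\mathbf e_1$ are a basis of $\bbR^d$, so all the charges generate a lattice. The vectors $\eps_jq_j$ include a basis and its negative. This gives the first assertions of Theorem \ref{thm:B}.

Let $Y^{\nu,\pm}$ be the passive vector obtained by placing $y^{1/2}u^{(\nu)}$, in the radial gauge, in the component $u$ of the multiplet $(\nu,\pm)$. Then $\mathcal LY^{\nu,\pm}=0$. This vector is $\calR$-invariant, $O_*(y^{3/2})$ near $0$, and $O_*(y^{-1/2})$ near $\infty$. It generates the active source
\[
 \tfrac12\calN''(X_0)(Y^{\nu,\pm},Y^{\nu,\pm})=\pm\mathcal G^\nu ,
\]
which has only the components $P$ and $E$. By \eqref{eq:SWfull} and the formula for $\varpi_0$,
\[
 \int_0^\infty\varpi_0(\mathcal G^\nu,z)\frac{\ud y}{y^2}=-J[u^{(\nu)},u^{(\nu)}](z),\qquad z\in\mathcal Z .
\]

\begin{lemma}\label{lem:active}
Let $\mathcal G$ be active and $\calR$-invariant, $O_*(y^{5/4})$ near $0$ and $O_*(y^{7/4})$ near $\infty$. Then there are constants $c_\nu$ and a solution of $\mathcal LY=\mathcal G+\sum_\nu c_\nu\mathcal G^\nu$ which is $O_*(y^{7/4})$ near $\infty$ and equals $y\iota c+O_*(y^{5/4})$ near $0$, for some $c\in\bbR^d$.
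\end{lemma}
\begin{proof}
Choose the $c_\nu$ so that the hypothesis of Lemma \ref{lem:fred} holds with $p=\frac74$. Subtract from the resulting solution a multiple of $Y^{\rm g}$, which is bounded at $\infty$.
\end{proof}

\section{Approximate solutions: Proof of Theorem \ref{thm:B}}\label{sec:B}
Insert $\sum_k\lmb^kX_k(t,y)$, with $y=r/\lmb$, into \eqref{eq:SW}. Since $r=\lmb y$, the equation at order $k\ge1$ is
\begin{equation}\label{eq:hier}
 \mathcal LX_k=\calN_k+y\mathcal B\big(\rd_t+\beta(k-1-y\rd_y)\big)X_{k-1}+y\mathcal MX_{k-1}.
\end{equation}
Here $\calN_k$ is a sum of products of at least two of $X_1,\dots,X_{k-1}$, whose indices add up to $k$. The coefficients of these products are polynomials in $X_0$.

We shall find each $X_k$ as a finite sum of moderate functions of $t$ times functions of $y$. The latter will be $O_*(y^{k-1/4})$ near $\infty$. Near $0$, they will be
\begin{equation}\label{eq:orders}
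 O_*(y^{5/4})\ \ (k=1),\qquad y\iota c+O_*(y^{5/4})\ \ (k=2),\qquad O_*(y^{k/2+1/4})\ \ (k\ge3).
\end{equation}
In this section, $\Phi,P,U,\bfu,V$ denote the components of $X_0$.

\pfstep{Step 1. The first order}
Let $Y^{\rm d}$ have the components
\[
 \Pi^{\rm d}=-yP,\qquad U^{\rm d}=\Big(\tfrac y2\Gamma+iq\cdot\int_0^y\tilde y\,V(\tilde y)\,\ud\tilde y\Big)U,
\]
all others being zero. It is active, $\calR Y^{\rm d}=-Y^{\rm d}$, and it obeys the bounds required of $X_1$. We claim that
\[
 \mathcal LY^{\rm d}=-y\mathcal B\,y\rd_yX_0 .
\]
Both sides are odd under $\calR$, so only the components $\Pi,\hat a,e,U$ need to be checked. The first two are immediate. The equation for $e$ is $2\im(\overline\Phi P)+\frac12\brk{\eps U,\Gamma\tau U}=0$, which is \eqref{eq:amp} for $X_0$.

For $U$, write $\rd_y\bfu=\mathcal D\bfu$ with $\mathcal D=i\Gamma(q\cdot V-\calK/y)$, and let $\bfu^{\rm d}=y^{-1/2}U^{\rm d}$. As $\Gamma\mathcal D-\mathcal D\Gamma=-2i\calK/y$, we have
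\[
 (\rd_y-\mathcal D)\bfu^{\rm d}=\big(\tfrac12\Gamma-i\calK+iy\,q\cdot V\big)\bfu=\Gamma(y\rd_y+\tfrac12)\bfu .
\]
This is the required equation, and the claim follows.

Let $c_\nu(t)$ be moderate functions, to be chosen in the next step. With $Y^{\rm m}$ from Lemma \ref{lem:passive}, we solve \eqref{eq:hier} for $k=1$ by
\[
 X_1=\beta Y^{\rm d}+Y^{\rm m}+\sum_{\nu,\pm}\frac{1\pm c_\nu}2\,Y^{\nu,\pm}.
\]

\pfstep{Step 2. The second order}
The right-hand side of \eqref{eq:hier} for $k=2$ is $O_*(y^{5/4})$ near $0$ and $O_*(y^{7/4})$ near $\infty$, with moderate coefficients. Different multiplets do not multiply each other in $\calN$, and $\mathcal M$ does not mix them. Hence its active part is
\begin{align*}
 &\tfrac12\beta^2\calN''(Y^{\rm d},Y^{\rm d})+\tfrac12\calN''(Y^{\rm m},Y^{\rm m})\\
 &\qquad+y\mathcal B\big(\beta'+\beta^2(1-y\rd_y)\big)Y^{\rm d}+y\mathcal MY^{\rm m}+\sum_\nu c_\nu\mathcal G^\nu ,
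\end{align*}
where we used $(\frac{1+c}2)^2-(\frac{1-c}2)^2=c$.

Every term here is $\calR$-invariant. The first four do not depend on the $c_\nu$, and they are combinations of fixed functions of $y$ with the coefficients $1,\beta',\beta^2$. We apply Lemma \ref{lem:active} to each of these functions. This determines the moderate functions $c_\nu(t)$ and the active part of $X_2$. The passive part is then given by Lemma \ref{lem:passive}(2).

\pfstep{Step 3. Higher orders}
Let $k\ge3$. By induction, the right-hand side of \eqref{eq:hier} is $O_*(y^{k-1/4})$ near $\infty$ and $O_*(y^{k/2+1/4})$ near $0$. For the latter bound, note that the term $y\iota c$ in \eqref{eq:orders} is annihilated by $\mathcal B$ and $\mathcal M$. It enters $\calN_k$ only through its product with the spinor of $X_{k-2}$, and that product has the required order.

By (i), there is a solution which is $O_*(y^{k/2+1/4})$ near $0$. Since $k-\frac14>\frac52=\max\Sigma$, it is $O_*(y^{k-1/4})$ near $\infty$, by (i) and (ii).

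\pfstep{Step 4. Summation}
For $t<0$, put $T_k(t,r)=\lmb^kX_k(t,r/\lmb)$. For $t\ge0$, put $T_0=X^\infty$, and $T_k=0$ if $k\ge1$. Let $n_1=\frac34$, and $n_k=\frac k2$ for $k\ge2$.

At fixed $r$, a time derivative produces only moderate factors and derivatives $y\rd_y$. So for $k\ge1$, each derivative $(r\rd_r)^i\rd_t^jT_k$ is $O(\lmb^{k-n_k-\dlt}r^{n_k})$ where $y\le1$, and $O(\lmb^{1/4-\dlt}r^{k-1/4})$ where $y\ge1$. Thus, for $t<0$ and $r\le1$,
\begin{equation}\label{eq:Tk}
 |(r\rd_r)^i\rd_t^jT_k|\le C_{i,j,k}\,\lmb^{1/8}r^{n_k}.
\end{equation}
Similarly, $T_0$ is bounded, and
\begin{equation}\label{eq:T0}
 |(r\rd_r)^i\rd_t^j(T_0-X^\infty)|\le C_{i,j,\dlt}\,\lmb^{-\dlt}\min(1,y^{-1/2})\le C_{i,j,\dlt}\,r^{-\dlt}\qquad(0<\dlt<\tfrac12).
\end{equation}
In particular, every $T_k$ is smooth across $t=0$ for $r>0$.

Let $\vartheta$ be a smooth cutoff, equal to one on $[0,1]$ and to zero on $[2,\infty)$. By \eqref{eq:Tk}, we can choose $r_k\to0$ so that
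\[
 |(r\rd_r)^i\rd_t^j(\vartheta(r/r_k)T_k)|\le2^{-k}\lmb^{1/8}r^{n_k-1/4}\qquad\text{for }i+j\le k .
\]
We define
\[
 X^{\rm a}=T_0+T_1+\sum_{k\ge2}\vartheta(r/r_k)T_k .
\]
Statement (1) of Theorem \ref{thm:B} follows from these bounds and \eqref{eq:T0}. So does the estimate in (2). The terms with $k\ge3$ add up to $O(r^{5/4})$, with all time derivatives. So regularity at the axis follows from Theorem \ref{thm:A} and \eqref{eq:orders}.

Finally, $X^{\rm a}-\sum_{k\le N}T_k=O(r^{N/2})$, with all derivatives $(r\rd_r)^i\rd_t^j$. By \eqref{eq:hier}, the error of $\sum_{k\le N}T_k$ consists of $r(\mathcal B\rd_t+\mathcal M)T_N$ and of products of the $T_k$ whose indices add up to more than $N$. By \eqref{eq:Tk} and \eqref{eq:T0}, every time derivative of $\mathrm{Err}$ is therefore $O(r^{N/2-1})$. As $N$ is arbitrary, (3) follows. \qed

\section{Sideways evolution: Proof of Theorem \ref{thm:C}}\label{sec:C}
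Fix $\zeta\in C_c^\infty(\bbR)$ with $\zeta=1$ on $[-1,1]$. It suffices to find $Y$, vanishing to infinite order at $r=0$ together with its time derivatives, such that
\begin{equation}\label{eq:rem}
 r\rd_rY=r(\mathcal B\rd_t+\mathcal M)Y+\calN(X^{\rm a}+Y)-\calN(X^{\rm a})-\zeta(t)\,\mathrm{Err}.
\end{equation}
Then $X=X^{\rm a}+Y$ solves \eqref{eq:SW} for $|t|\le1$.

For $r>0$, equation \eqref{eq:rem} is a semilinear symmetric hyperbolic system, with $r$ as the time variable and $t\in\bbR$ as the space variable. For small $\varrho>0$, let $Y_\varrho$ be its solution for $r\ge\varrho$ with $Y_\varrho=0$ at $r=\varrho$. It remains smooth as long as it remains bounded. We use the norms
\[
 \nrm Y_j^2=\sum_{i\le j}\nrm{(r\rd_t)^iY}_{L^2_t}^2 .
\]

Assume that $\nrm{Y_\varrho}_{L^\infty_t}\le1$. The functions $(r\rd_t)^iX^{\rm a}$ are bounded. So the Moser inequality, applied in the variable $t/r$, gives
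\[
 \nrm{\calN(X^{\rm a}+Y_\varrho)-\calN(X^{\rm a})}_j\le C_j\nrm{Y_\varrho}_j .
\]
The operator $\mathcal B\rd_t$ is skew-adjoint, and $[r\rd_r,(r\rd_t)^i]=i(r\rd_t)^i$. The energy estimate is therefore
\[
 r\rd_r\nrm{Y_\varrho}_j\le K_j\nrm{Y_\varrho}_j+C_{j,N}r^N ,
\]
with constants independent of $\varrho$. For $N>K_j$, it follows that
\begin{equation}\label{eq:flat}
 \nrm{Y_\varrho(r)}_j\le C_{j,N}\int_\varrho^r\Big(\frac rs\Big)^{K_j}s^N\frac{\ud s}s\le C'_{j,N}r^N .
\end{equation}

By the Sobolev inequality, $\nrm{Y_\varrho}_{L^\infty_t}\le Cr^{-1/2}\nrm{Y_\varrho}_1$. By \eqref{eq:flat}, this is at most $\frac12$ for $r\le r_0$, where $r_0>0$ is independent of $\varrho$. A continuity argument shows that $Y_\varrho$ exists on $[\varrho,r_0]$ and satisfies \eqref{eq:flat} there, for all $j$ and $N$.

The equation then bounds the $r$-derivatives of $Y_\varrho$ on compact subsets of $(0,r_0]$. So a subsequence converges locally in $C^\infty$ as $\varrho\to0$. The limit solves \eqref{eq:rem}. By \eqref{eq:flat} and the Sobolev inequality, it satisfies $|\rd_t^jY|\le C_{j,N}r^N$ for all $j$ and $N$. This proves Theorem \ref{thm:C}, and with it the Main Theorem. \qed

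\appendix
\section{List of symbols}
\begin{center}\footnotesize
\begin{tabular}{c c p{23em}}
{\bfseries Symbol}&{\bfseries Ref.}&{\bfseries Description}\\
$\lmb,\beta$&\S\ref{subsec:main}&Scale of concentration and its logarithmic derivative\\
$\Gamma,\tau,\calK$&\S\ref{subsec:sph}&Matrices of the radial Dirac operator\\
$X,\calN,\mathcal B,\mathcal M$&\eqref{eq:SW}&Unknown and coefficients of the sideways system\\
$X^0,X^\infty$&\S\ref{subsec:sph}&Vacua at the two ends of the profile\\
$\Sigma$&\S\ref{subsec:sph}&Exponents of the linearization at a vacuum\\
$\calR$&Section \ref{sec:pre}&Time reversal\\
$\bfH,\ J[u,\tilde u]$&\S\ref{subsec:S3}&Dirac operator on $\bbS^3$ and current functional\\
$\xi_D,\xi_S,\xi_0,\xi_1$&Section \ref{sec:A}&Zero modes of the profile\\
$\mathcal L,\mathcal Z,\mathcal C$&Section \ref{sec:lin}&Linearized operator, obstructions and available controls\\
$Y^{\nu,\pm},\mathcal G^\nu$&\S\ref{subsec:choice}&Chosen controls and their sources
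\end{tabular}
\end{center}

\end{document}
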